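\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Hel}{d_{\mathrm{Hel}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\op}{\mathrm{op}}

\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Stein kernels for comparison of distributions\\ in any dimension}
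\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the comparison of Stein kernels controls the total
variation distance in every dimension, with a universal constant. For
any log-concave target on $\R^d$ the total variation distance is at
most $3/2$ times the Stein discrepancy. Through moment maps the same
bound compares two distributions, neither of which need be
log-concave. For positive semidefinite kernels we find the optimal
inequality in terms of the square root of the kernel; the best linear
constant is $\sqrt{e/2}$. For the Gaussian target the constant $3/2$
improves to $1/2+o(1)$ as the discrepancy tends to zero, and this is
optimal too. We also bound the Hellinger distance. The results are
applied to sums of independent vectors and to vectors on Wiener space.
\end{abstract}

\tableofcontents

\section{Introduction}

Stein's method \cite{S72,S86} measures the distance between two
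distributions by the extent to which one of them violates an
integration by parts formula satisfied by the other. Ley, Reinert and
Swan \cite[Section 5.1]{LRS} turned this principle into a general
comparison theorem on the real line. For $X_i$ with density $p_i$ and
a function $\omega$ with mean zero under both laws, write
$\cT_i^{-1}\omega(x)=p_i(x)^{-1}\int_{-\infty}^x\omega p_i$. Their
theorem gives, in \cite[Section 5.2]{LRS},
\begin{equation}\label{eq:LRS}
 \sup_{h\in\mathcal H}|\E h(X_1)-\E h(X_2)|\le
 \kappa\,\E\big|\cT_1^{-1}\omega(X_2)-\cT_2^{-1}\omega(X_2)\big| .
\end{equation}
For centered laws and $\omega(x)=-x$, the function
$\tau_i=\cT_i^{-1}\omega$ is the \emph{Stein kernel} of $X_i$. The
factor $\kappa$ is a uniform bound on derivatives of solutions of the
Stein equation, and it depends on the target $X_1$.

On the line these factors are now well understood
\cite{ES,RS}, and total variation bounds in terms of Stein kernels go
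back to \cite{CPU,PP}. In dimension $d\ge2$ the argument breaks down,
because solutions of the Stein equation with bounded data can have
unbounded second derivatives. This already happens for the Gaussian
target, and it motivated the entropic approach of Nourdin, Peccati and
Swan \cite{NPS} and of Ledoux, Nourdin and Peccati \cite{LNP}. There
the \emph{Stein discrepancy} $S=(\E\|\tau-I\|^2)^{1/2}$ is shown to
dominate the quadratic Wasserstein distance. The total variation
bounds, however, need further information such as finite Fisher
information, and they lose a logarithmic factor. The univariate
Hellinger bounds of \cite{AM} likewise require score functions. For
non-Gaussian multivariate targets, the kernel comparisons known to us
are in Wasserstein distance and need structural assumptions
\cite{FM,MRRS}. The closest is that of Fathi and Mikulincer \cite{FM},
for uniformly log-concave targets. It has a logarithmic rate and
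involves a norm of the relative density, unless the square root of the
target's kernel is Lipschitz.

In this paper we show that in total variation a comparison of the type
\eqref{eq:LRS} holds in every dimension, with a numerical constant in
place of $\kappa$. Let $\mu$ be any log-concave law on $\R^d$ and let
$\tau$ be a Stein kernel of a law $\nu$ relative to $\mu$. Then
\begin{equation}\label{eq:intro1}
 \TV(\mu,\nu)\le \tfrac32\,S .
\end{equation}
The law $\nu$ need not have a density, and $\tau$ need not be
positive. When $\tau$ is positive semidefinite we obtain, with
$B=(\E\|\sqrt\tau-I\|^2)^{1/2}\le S$,
\begin{equation}\label{eq:intro2}
 \mu(A)\le\frac{\nu(A)+\lambda}{1+\lambda}\,e^{B^2/\lambda}
 \qquad\text{for all Borel sets $A$ and all }\lambda>0 .
\end{equation}
This is sharp for each $\lambda$ and each value of
$\nu(A)\in(0,1)$. A change of variables then removes log-concavity:
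\begin{equation}\label{eq:intro3}
 \TV(X_1,X_2)\le\tfrac32
 \big(\E\|\tau_2(X_2)\tau_1(X_2)^{-1}-I\|^2\big)^{1/2}.
\end{equation}
Here $\tau_1$ is Fathi's kernel \cite{F} of $X_1$ and $\tau_2$ is any
Stein kernel of $X_2$. The target may be, for instance, any centered
law with a positive, locally H\"older density on $\R^d$.

We do not solve a Stein equation. The test functions are transport
maps, and several ingredients come from earlier work. Brenier maps were used as
test functions by Cordero-Erausquin \cite{CE} for functional
inequalities and by Serre \cite{Se} for divergence-free positive
tensors. Our maps are an entropic regularization of the barycentric
transport studied by Gozlan and Juillet \cite{GJ}. The use of the
Cram\'er--Rao inequality for entropic maps is due to Chewi and
Pooladian \cite{CP}. Local, dimension-dependent relatives of
\eqref{eq:intro1}, proved by singular integrals, occur in geometric
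measure theory \cite{DR,BW}.

\subsection*{Outline of the paper}

Section~\ref{sec:simple} explains the argument in the simplest case.
Section~\ref{sec:tools} contains the definitions and constructs the
test maps. The comparison theorems and their optimality are proved in
Section~\ref{sec:comp}, and Section~\ref{sec:bounds} gives two
applications.

Throughout, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the
Hilbert--Schmidt product and norm, and $\|\cdot\|_\op$ is the operator
norm. We set $\TV(\mu,\nu)=\sup_A(\mu(A)-\nu(A))$ and
$\Hel(\mu,\nu)^2=\int(\sqrt{d\mu}-\sqrt{d\nu})^2$.

\section{The comparison for smooth densities and positive kernels}
\label{sec:simple}

The computation in this section is formal. It serves as a guide and is
not used in the proofs. Let $\mu=e^{-V}dx$ with $V$ convex, and let
$X\sim\nu$ satisfy
$\E[\nabla V(X)\cdot\nabla\phi(X)]=\E\langle\tau,\nabla^2\phi(X)\rangle$
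with $\tau\ge0$. Put $\pi=\mu(\cdot\,|A)$ and
$\rho=(\nu+\lambda\pi)/(1+\lambda)$. Let $T$ be the Brenier map from
$\rho$ to $\mu$, let $t_1,\dots,t_d$ be the eigenvalues of $\nabla T$,
and consider
\[
 H=V-V\circ T+\sum_i(1-1/t_i).
\]
This function has three properties.
\begin{itemize}
\item By convexity, $V(x)-V(y)\ge\nabla V(y)\cdot(x-y)$ at $y=T(x)$.
 Integrating by parts in $y$ gives $\int H\,d\rho\ge0$.
\item Since $1-1/t\le\log t$, the change of variables formula gives
 $H\le\log(d\rho/d\mu)$. Hence
 $\int H\,d\pi\le\log(\rho(A)/\mu(A))$.
\item Take $\nabla\phi(x)=x-T(x)$ in the Stein identity. Convexity of
 $V$ and the inequality $s(1-t)+1-1/t\le(1-\sqrt s)^2$ give
 $\int H\,d\nu\le B^2$.
\end{itemize}
Together they yield \eqref{eq:intro2}.

If $\tau$ has a negative eigenvalue, the third step fails because
$\nabla T$ is unbounded. The kernels produced by Malliavin calculus or
by a Poincar\'e inequality are not known to be positive, so this case
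matters. We shall construct smooth maps with $\nabla T\le KI$ which
keep the first two properties, up to a bounded error for each
eigenvalue close to $K$.

\section{Stein kernels and test maps}\label{sec:tools}

\subsection{The setup}

Let $\mu=e^{-V}dx$ be a probability measure, where
$V:\R^d\to(-\infty,\infty]$ is convex and lower semicontinuous.
Integrability implies $V(x)\ge a|x|-b$ for some $a>0$ and $b$.

\begin{definition}\label{def:kernel}
Let $X\sim\nu$ be square integrable. An integrable random symmetric
matrix $\tau$ is a \emph{Stein kernel of $X$ relative to $\mu$} if
there is a square integrable random vector $\xi$, with
$\xi\in\partial V(X)$ almost surely, such that
\begin{equation}\label{eq:stein}
 \E[\xi\cdot\nabla\phi(X)]=\E\langle\tau,\nabla^2\phi(X)\rangle
 \qquad\text{for all }\phi\in C_c^\infty(\R^d).
\end{equation}
We write $S^2=\E\|\tau-I\|^2$ and, if $\tau\ge0$,
$B^2=\E\|\sqrt\tau-I\|^2$.
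\end{definition}

For the standard Gaussian target we have $\xi=X$, and this is the
weaker of the two notions of kernel in \cite{LNP}. A non-symmetric
solution of \eqref{eq:stein} can be replaced by its symmetric part,
which does not increase $S$. By cutting off and dominated convergence,
\eqref{eq:stein} extends to all smooth $\phi$ with bounded Hessian.

\begin{lemma}\label{lem:moment}
If $\xi\in\partial V(X)$ and $\tau$ are square integrable and satisfy
\eqref{eq:stein}, then $X$ is square integrable.
\end{lemma}

\begin{proof}
Translate so that $V(0)<\infty$. Then
$\xi\cdot X\ge V(X)-V(0)\ge a|X|-b'$. With no moment assumption on
$X$, \eqref{eq:stein} extends to smooth $\phi$ with bounded gradient
and Hessian. Take $\nabla\phi(x)=xw(x)$, where
$w(x)=(1+|x|^2)^{1/2}/(1+\eta|x|^2)$. Then
$\|\nabla^2\phi\|\le(\sqrt d+3)w$, so
$\E[|X|w(X)]\le c\,(\E w(X)^2)^{1/2}$ with $c$ independent of $\eta$.
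Since $w^2\le w+|x|w$, we get $\E w(X)^2\le(1+c)^2$. Let $\eta\to0$.
\end{proof}

Most of the work will be done for targets of the following kind.

\begin{assumption}\label{ass}
The target has density $e^{-U}$, where $U$ is smooth and
$L^{-1}I\le\nabla^2U\le LI$ for some $L<\infty$.
\end{assumption}

\begin{lemma}\label{lem:smooth}
In the setting of Definition~\ref{def:kernel} there are laws
$\mu_n=e^{-U_n}dx$ satisfying Assumption~\ref{ass} and numbers
$\alpha_n\to0$ such that $\TV(\mu_n,\mu)\to0$ and
\begin{equation}\label{eq:approx}
 \E[U_n(X)-U_n(T(X))]\le\E\langle\tau,I-\nabla T(X)\rangle+\alpha_n
\end{equation}
for every smooth gradient map $T$ with bounded derivative.
\end{lemma}

\begin{proof}
The functions $V_n(x)=\inf_y\{V(y)+\frac n2|x-y|^2\}$ are convex, have
$n$-Lipschitz gradients and increase to $V$. Moreover $e^{-V_1}$ is
integrable. Convolve $V_n$ with a smooth centered density supported in
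the ball of radius $1/n$, and add $|x|^2/(2n)$. The result $U_n$
satisfies $n^{-1}I\le\nabla^2U_n\le(n+1)I$ and
\[
 V_n\le U_n\le V_n+(1+|x|^2)/(2n).
\]
Hence $e^{-U_n}\to e^{-V}$ in $L^1$. Since $\xi\in\partial V(X)$, we
have $V_n(y)\ge V(X)+\xi\cdot(y-X)-|\xi|^2/(2n)$ for all $y$.
Therefore
\[
 U_n(X)-U_n(y)\le\xi\cdot(X-y)+(1+|X|^2+|\xi|^2)/(2n).
\]
Take $y=T(X)$ and apply \eqref{eq:stein} with $\nabla\phi(x)=x-T(x)$.
Finally add a constant to $U_n$ to normalize it.
\end{proof}

In the rest of Section~\ref{sec:tools}, $\mu=e^{-U}dx$ satisfies
Assumption~\ref{ass}.

\subsection{A covariance inequality}

If $Y\sim\mu$, then $\E[\nabla U(Y)\cdot(Y-\E Y)]=d$. After
multiplying $\mu$ by a log-concave factor, $d$ can be replaced by the
number of directions in which the new law is not concentrated. This is
the reason why our bounds do not depend on the dimension.

\begin{lemma}\label{lem:cov}
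Let $F:\R^d\to\R$ be convex and let $Q\propto e^{-U-F}dx$ be a
probability measure with mean $\bar y$. If its covariance matrix has
exactly $k$ eigenvalues larger than $r$, then
\[
 \int\nabla U(y)\cdot(y-\bar y)\,Q(dy)\le k+o(1)\qquad(r\to0),
\]
where the error term depends only on $r$, $d$ and $L$.
\end{lemma}

\begin{proof}
Translate so that $\bar y=0$, and move an affine function from $U$ to
$F$ so that $U(0)=0$ and $\nabla U(0)=0$. The integral is unchanged.
By strong log-concavity, $\int|y|^4dQ$ is bounded in terms of $d$ and
$L$. Write $y=(y_1,y_2)$, where $y_1\in\R^k$ is the component along
the $k$ leading eigenvectors, so that $\int|y_2|^2dQ\le dr$. With
$U_1(y_1)=U(y_1,0)$ we have
\[
 |U(y)-U_1(y_1)|\le L|y||y_2|,\qquad
 |\nabla U(y)\cdot y-\nabla U_1(y_1)\cdot y_1|\le2L|y||y_2| .
\]
The second bound settles the case $k=0$.

Let $k\ge1$. The convex set
$\Omega=\{|y|\le r^{-1/8},\,|y_2|\le r^{1/4}\}$ has $Q$-measure
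$1-o(1)$, and $|U-U_1|\le Lr^{1/8}$ on it. So the probability measure
$Q'\propto\II_\Omega\, e^{-U_1(y_1)-F(y)}dy$ has density
$(1+o(1))\II_\Omega$ with respect to $Q$. Let $Y'$ have the law of
$y_1$ under $Q'$. By the fourth moment bound, $\E Y'=o(1)$ and
\[
 \int\nabla U(y)\cdot y\,dQ=\E[\nabla U_1(Y')\cdot(Y'-\E Y')]+o(1).
\]
By Pr\'ekopa's theorem, $Y'$ has density $e^{-U_1-F_1}$ with $F_1$
convex and of bounded domain. For $0<s<1$ put $Y_s=sY'+(1-s)\E Y'$. A
change of variables gives
\[
 \E\exp\big((U_1+F_1)(Y')-(U_1+F_1)(Y_s)\big)\le s^{-k}.
\]
Convexity gives $\E F_1(Y_s)\le\E F_1(Y')$. By Jensen's inequality,
therefore, $\E[U_1(Y')-U_1(Y_s)]\le k\log(1/s)$. Divide by $1-s$ and
let $s\to1$.
\end{proof}

\subsection{The test maps}

Fix $K>1$, put $\theta=1/K$, and let $\rho$ be any probability measure
on $\R^d$ with finite second moment.

\begin{lemma}\label{lem:maps}
For each $\eps>0$ there are a pair $(W,Y)$ with $W\sim\rho$ and
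$Y\sim\mu$, a smooth convex function $\psi$, and a smooth gradient map
$T=T_\eps$ on $\R^d$ with the following properties. Set
$z(x)=x-\theta T(x)$, and let $Q_x$ be the probability measure
proportional to $e^{(z(x)\cdot y-\psi(y))/\eps}\mu(dy)$.
\begin{enumerate}[(i)]
\item The law of $Y$ given $W$ is $Q_W$, and
 $\E[z(W)\,|\,Y]=\nabla\psi(Y)$.
\item For every $x$, the mean of $Q_x$ is $T(x)$, and its covariance
 $C(x)$ satisfies
 \begin{equation}\label{eq:gradT}
  \nabla T(x)^{-1}=\theta I+\eps C(x)^{-1}.
 \end{equation}
 In particular $0<\nabla T<KI$.
\item For all $x$ and $x'$,
 $\int e^{(y-T(x'))\cdot(z(x')-z(x))/\eps}\,Q_x(dy)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the couplings $\gamma$ of $\rho$ and $\mu$, minimize
\[
 -\E[W\cdot Y]+\tfrac\theta2\,\E\big|\E[Y|W]\big|^2
 +\eps\,\KL(\gamma\,|\,\rho\otimes\mu),\qquad (W,Y)\sim\gamma .
\]
The couplings form a weakly compact set. The functional is lower
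semicontinuous on it, because
$\E|\E[Y|W]|^2=\sup_{g}\E[2g(W)\cdot Y-|g(W)|^2]$ over bounded
continuous $g$. Let $\gamma$ be a minimizer, and put
$z_0(x)=x-\theta\,\E[Y|W=x]$.

The conditional mean is affine in $\gamma$ and relative entropy is
convex. Comparing $\gamma$ with $(1-s)\gamma+s\gamma'$ as $s\to0$, we
find that $\gamma$ also minimizes
\[
 \gamma'\mapsto\int\tfrac12|z_0(x)-y|^2d\gamma'
 +\eps\,\KL(\gamma'\,|\,\rho\otimes\mu).
\]
For a measurable cost $c\ge0$ in $L^1(\rho\otimes\mu)$, the minimizer
of such a problem has a density of the form
$e^{(f(x)+g(y)-c(x,y))/\eps}$ with respect to $\rho\otimes\mu$, with
$f,g$ finite and measurable; see \cite{Cs} and \cite[Theorem 4.2]{Nu}.
So $\gamma$ has density $e^{(z_0(x)\cdot y-a(x)-\psi(y))/\eps}$ for
some $a$ and $\psi$. The second marginal condition reads
\[
 \psi(y)=\eps\log\int e^{(z_0(x)\cdot y-a(x))/\eps}\rho(dx)
\]
for almost every $y$, and we take it as the definition of $\psi$ for
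all $y$. This function is convex and finite almost everywhere, hence
finite everywhere. Being a finite log-Laplace transform it is smooth,
and $\nabla\psi(Y)=\E[z_0(W)|Y]$.

Next let
$\Lambda(z)=\eps\log\int e^{(z\cdot y-\psi(y))/\eps}\mu(dy)$. It is
finite because $U$ is strongly convex. Its gradient and Hessian are
the mean and $\eps^{-1}$ times the covariance of the corresponding
tilted law. Thus $z\mapsto z+\theta\nabla\Lambda(z)$ is a
diffeomorphism of $\R^d$. Let $z(x)$ be its inverse and put
\[
 T(x)=\nabla\Lambda(z(x))=K(x-z(x)).
\]
Differentiation gives (ii). As $\nabla T$ is symmetric, $T$ is a
gradient. Since $\E[Y|W]=\nabla\Lambda(z_0(W))$, we have $z_0=z$
$\rho$-almost everywhere, which gives (i). Finally, (iii) is the
convexity inequality
$\Lambda(z')-\Lambda(z)\le\nabla\Lambda(z')\cdot(z'-z)$.
\end{proof}

Let $t_1(x),\dots,t_d(x)$ be the eigenvalues of $\nabla T_\eps(x)$.
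Call $t_i$ \emph{saturated} if
\[
 t_i>K_\eps:=(\theta+\sqrt\eps)^{-1},
\]
and let $k_\eps(x)$ be the number of saturated eigenvalues. By
\eqref{eq:gradT}, this is also the number of eigenvalues of $C(x)$
larger than $\sqrt\eps$. Define
\[
 H_\eps^0=U-U\circ T_\eps+\sum_i(1-1/t_i),\qquad
 H_\eps=H^0_\eps+\theta k_\eps .
\]

\begin{lemma}\label{lem:mean}
These functions are $\rho$-integrable, and
$\liminf_{\eps\to0}\int H_\eps\,d\rho\ge0$. If $\mu$ is standard
Gaussian, then also $\liminf_{\eps\to0}\int H^0_\eps\,d\rho\ge0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:maps}(i), $\nabla\psi\in L^2(\mu)$. Integration by
parts, justified by a cutoff and $\Delta\psi\ge0$, gives
\[
 \E[\nabla U(Y)\cdot z(W)]=\E[\nabla U(Y)\cdot\nabla\psi(Y)]
 =\E\Delta\psi(Y).
\]
The Cram\'er--Rao inequality states that a smooth log-concave density
$e^{-\Theta}$ with covariance $C$ satisfies
$\int\Delta\Theta\,e^{-\Theta}\ge\tr C^{-1}$. Applying it to $Q_W$ and
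using \eqref{eq:gradT}, we get
\[
 \E\Delta\psi(Y)+\eps Ld\ \ge\ \eps\,\E\tr C(W)^{-1}
 =\E\tr\nabla T(W)^{-1}-\theta d .
\]
This proves integrability. Now
$W-Y=z(W)-(1-\theta)Y-\theta(Y-T(W))$ and
$\E[\nabla U(Y)\cdot Y]=d$. Writing
$v=\E[\nabla U(Y)\cdot(Y-T(W))]$, we obtain
\begin{equation}\label{eq:key}
 \E[\nabla U(Y)\cdot(W-Y)]\ge
 \E\tr\nabla T(W)^{-1}-d-\theta v-\eps Ld .
\end{equation}
Since $U$ is convex and $T(W)=\E[Y|W]$,
\begin{equation}\label{eq:convex}
 \E U(W)-\E U(T(W))\ge\E U(W)-\E U(Y)\ge\E[\nabla U(Y)\cdot(W-Y)].
\end{equation}
Hence $\int H^0_\eps\,d\rho\ge-\theta v-\eps Ld$.
Lemma~\ref{lem:cov}, applied to $Q_W$ with $r=\sqrt\eps$, gives
$v\le\E k_\eps(W)+o(1)$. The first claim follows.

In the Gaussian case $v=\E|Y-T(W)|^2$. The two gaps in
\eqref{eq:convex} are $v/2$ and $\E|W-Y|^2/2\ge v/2$, and together
they absorb the term $\theta v$ in \eqref{eq:key}.
\end{proof}

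\subsection{The Jacobians of the test maps}

Put $J_\eps=e^{-U\circ T_\eps}\det\nabla T_\eps$. If $T_\eps$
transported $\rho$ to $\mu$, this would be the density of $\rho$. The
next lemma is a substitute for that identity.

\begin{lemma}\label{lem:jac}
Let $A$ be compact, let $m=\min(1,e/K)$, and let $w:A\to[m,1]$ be
Borel. Along some sequence $\eps\to0$, the numbers
$\rho(A^c\cap\{k_\eps\ge1\})$ converge to a limit $b$, and
\[
 \limsup\int_Aw\,\min\Big(1,\frac e{\|\nabla T_\eps\|_\op}\Big)
 J_\eps\,dx\le\int_Aw\,d\rho+mb .
\]
\end{lemma}

\begin{proof}
The maps $T_\eps$ are $K$-Lipschitz and $\int T_\eps\,d\rho=\int y\,d\mu$.
So we may choose a sequence along which $b$ exists, $T_\eps\to T$
locally uniformly, and the pairs of Lemma~\ref{lem:maps}, now written
$(W_\eps,Y_\eps)$, converge in law to a pair $(W,Y)$. The limit
$T=\nabla\Phi$ is $K$-Lipschitz, with $\Phi$ convex. Set
$z(x)=x-\theta T(x)$ and
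\[
 \widetilde W=W+\theta(Y-T(W)).
\]

\emph{Step 1: $Y=T(\widetilde W)$.} By Lemma~\ref{lem:maps}(iii) and
Markov's inequality, for fixed $x'$ and $\eta>0$,
\[
 \PP\big((Y_\eps-T_\eps(x'))\cdot(z_\eps(x')-z_\eps(W_\eps))>\eta\big)
 \le e^{-\eta/\eps}.
\]
Thus $(Y-T(x'))\cdot(z(x')-z(W))\le0$ almost surely. By continuity
this holds for all $x'$ simultaneously. For $x'=\widetilde W$ we have
$z(x')-z(W)=\theta(Y-T(x'))$, and the claim follows.

\emph{Step 2: the event $\{\widetilde W\ne W\}$.} Lipschitz maps
preserve null sets, so by Step 1 the law of $\widetilde W$ is
absolutely continuous. In particular $T$ is almost surely
differentiable at $\widetilde W$. Step 1 also gives
$T(\widetilde W)-T(W)=K(\widetilde W-W)$, which forces the
$K$-Lipschitz map $T$ to be affine on the segment $[W,\widetilde W]$.
Let $\Gamma$ be the set of points where $T$ is differentiable and
$\|\nabla T\|_\op=K$. We conclude that, almost surely,
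\begin{equation}\label{eq:moved}
 \widetilde W\ne W\ \Longrightarrow\ \widetilde W\in\Gamma .
\end{equation}
Where $k_\eps=0$ we have $\tr C\le d\sqrt\eps$. Therefore
\[
 \PP(W_\eps\notin A,\ |Y_\eps-T_\eps(W_\eps)|>\eta)
 \le\rho(A^c\cap\{k_\eps\ge1\})+d\sqrt\eps/\eta^2 .
\]
The conditions on the left define an open set. Letting $\eps\to0$ and
then $\eta\to0$ gives
\begin{equation}\label{eq:b}
 \PP(W\notin A,\ \widetilde W\ne W)\le b .
\end{equation}

\emph{Step 3: for bounded Borel $g\ge0$ with bounded support,}
\begin{equation}\label{eq:weak}
 \limsup\int gJ_\eps\,dx\le\E g(\widetilde W).
\end{equation}
Let $F$ be compact. As $T_\eps$ is injective,
$\int_FJ_\eps\,dx=\mu(T_\eps(F))$, and the upper limit of this is at
most $\mu(T(F))$. Almost every $y$ has at most one preimage under $T$,
because $T^{-1}\{y\}=\partial\Phi^*(y)$. By Step 1, then,
$\mu(T(F))=\PP(\widetilde W\in F)$. The functions $J_\eps$ are
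uniformly bounded. So inner regularity of Lebesgue measure extends
\eqref{eq:weak} from compact sets to bounded Borel sets, and uniform
approximation by simple functions gives the general case.

\emph{Step 4: conclusion.} The matrices $\nabla T_\eps$ converge to
$\nabla T$ weakly in $L^1(A)$. By weak lower semicontinuity,
\[
 \liminf\int_{A\cap\Gamma}\|\nabla T_\eps\|_\op\,dx\ge\int_{A\cap\Gamma}K\,dx .
\]
Since $\|\nabla T_\eps\|_\op\le K$, these norms tend to $K$ in measure
on $A\cap\Gamma$. Extend $w$ by zero and put
$g=w(\II_{\Gamma^c}+m\II_\Gamma)$. By \eqref{eq:weak}, the upper limit
in the statement is at most $\E g(\widetilde W)$. If $\widetilde W=W$
then $g(\widetilde W)\le w(W)$. Otherwise \eqref{eq:moved} gives
$g(\widetilde W)\le m\le w(W)+m\,\II(W\notin A)$. Now use
\eqref{eq:b}.
\end{proof}

\section{Distributional comparisons}\label{sec:comp}

We return to a general log-concave target $\mu$.

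\subsection{Comparing with a log-concave target}

For $K\ge3$ and $s\in\R$ define
\[
 c_K(s)=\max\big\{(1-\sqrt{s_+})^2,\ 1+e/K-(K-1)s\big\}.
\]
For a symmetric matrix $\tau$, $\tr c_K(\tau)$ is the sum of $c_K$
over its eigenvalues.

\begin{theorem}\label{th:main}
Let $\mu$ be a log-concave law with a density on $\R^d$, and let $\tau$ be a Stein
kernel of $X\sim\nu$ relative to $\mu$. For all Borel sets $A$, all
$\lambda>0$ and all $K\ge3$,
\begin{equation}\label{eq:main}
 \lambda\log\frac{(1+\lambda)\,\mu(A)}{\nu(A)+\lambda}
 \le D_K:=\E\tr c_K(\tau).
\end{equation}
If $\tau\ge0$, then $D_K$ can be replaced by $B^2$; that is,
\eqref{eq:intro2} holds.
\end{theorem}

\begin{remark}\label{rem:cost}
The supremum of $s(1-t)+1-1/t$ over $0<t\le K$ equals $(1-\sqrt s)^2$
for $s\ge K^{-2}$, and $1-1/K-(K-1)s$ otherwise. For $s<K^{-2}$ the
affine term in the definition of $c_K$ exceeds $1$. Consequently
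\begin{equation}\label{eq:cK}
 c_K(s)=\max\Big\{\sup_{0<t\le K}\big[s(1-t)+1-1/t\big],\
 1+e/K-(K-1)s\Big\},
\end{equation}
so $c_K$ is convex. Completing the square gives
$c_K(s)\le M_K(1-s)^2$ with $M_K=(K-1)^2/(4(K-2-e/K))\ge1$. In
particular $D_5\le1.63\,S^2$ and $D_6\le2S^2$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose first that $\mu=e^{-U}dx$ satisfies Assumption~\ref{ass} and
that, in place of \eqref{eq:stein}, inequality \eqref{eq:approx} holds
for $U$ with error $\alpha$. Let $A$ be compact with $\mu(A)>0$, let
$m=e/K$, and let $w:A\to[m,1]$ be Borel. Apply
Section~\ref{sec:tools} to
\[
 \rho=\frac{\nu+\lambda\pi}{1+\lambda},\qquad\pi=\mu(\cdot\,|A),
\]
and work along the sequence of Lemma~\ref{lem:jac}. Put
$\beta=(1+\lambda)b=\lim\nu(A^c\cap\{k_\eps\ge1\})$.

\emph{A lower bound for $\int H_\eps\,d\nu$.} Take $\eps$ so small
that $K_\eps\ge e$. The eigenvalue $t_i$ contributes
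$1-1/t_i+\theta\,\II(t_i>K_\eps)\le\min(1,\log t_i)$ to $H_\eps$.
Hence
\[
 e^{H_\eps-U}\le\min(1,e/\|\nabla T_\eps\|_\op)\,J_\eps .
\]
By Jensen's inequality and Lemma~\ref{lem:jac},
\[
 \limsup\int(H_\eps+\log w)\,d\pi
 \le\log\frac{\int_Aw\,d\rho+mb}{\mu(A)} .
\]
Lemma~\ref{lem:mean} says that
$\int H_\eps\,d\nu\ge-\lambda\int H_\eps\,d\pi-o(1)$. Therefore
\begin{equation}\label{eq:lower}
 \liminf\int H_\eps\,d\nu\ge R:=\lambda\int\log w\,d\pi+
 \lambda\log\frac{(1+\lambda)\mu(A)}
 {\int_Aw\,d\nu+\lambda\int w\,d\pi+m\beta}.
\end{equation}

\emph{An upper bound.} Let $s_1,\dots,s_d$ be the diagonal entries of
$\tau$ in an orthonormal eigenbasis of $\nabla T_\eps(X)$. By
\eqref{eq:approx},
\begin{equation}\label{eq:upper}
 \int(H_\eps+mk_\eps)\,d\nu\le\alpha+\E\sum_i
 \Big[s_i(1-t_i)+1-\frac1{t_i}+(\theta+m)\II(t_i>K_\eps)\Big].
\end{equation}
By \eqref{eq:cK}, an unsaturated term is at most $c_K(s_i)$. Since
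$1/t_i\ge\theta$, a saturated term is at most
$c_K(s_i)+(K-K_\eps)|s_i|$. As $c_K$ is convex,
$\sum_ic_K(s_i)\le\tr c_K(\tau)$. Letting $\eps\to0$ and using
\eqref{eq:lower}, we obtain
\begin{equation}\label{eq:master}
 R+m\beta\le D_K+\alpha,\qquad\text{where }0\le\beta\le\nu(A^c).
\end{equation}

\emph{Conclusion.} Take $w=1$. Since
$\lambda\log(1+m\beta/(\nu(A)+\lambda))\le m\beta$, inequality
\eqref{eq:master} gives \eqref{eq:main} with $D_K+\alpha$ on the
right. For a general target, apply this to the laws $\mu_n$ of
Lemma~\ref{lem:smooth} and let $n\to\infty$. Borel sets are handled by
inner regularity of $\mu$. Finally, for $s\ge0$ we have
$c_K(s)\le2+s$ and $c_K(s)\to(1-\sqrt s)^2$ as $K\to\infty$. So
$D_K\to B^2$ when $\tau\ge0$.
\end{proof}

\begin{corollary}\label{cor:tv}
In the setting of Theorem~\ref{th:main},
\[
 \TV(\mu,\nu)\le\tfrac32\,S\qquad\text{and}\qquad\Hel(\mu,\nu)\le5S .
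\]
If $\tau\ge0$, then $\delta=\TV(\mu,\nu)$ satisfies
\begin{equation}\label{eq:sharp}
 \delta\log(1+\delta)\le B^2\qquad\text{and}\qquad
 \delta\le\sqrt{e/2}\;B .
\end{equation}
\end{corollary}

\begin{proof}
Let $D$ stand for $D_K$ or, if $\tau\ge0$, for $B^2$. Assume
$\delta=\TV(\mu,\nu)>0$ and choose $A$ with $\mu(A)=\nu(A)+\delta$.
For $\lambda\ge\delta$ we have
$\mu(A)/(\nu(A)+\lambda)\ge\delta/\lambda$, so
\begin{equation}\label{eq:profile}
 \lambda\log\frac{(1+\lambda)\delta}{\lambda}\le D
 \qquad\text{for all }\lambda\ge\delta .
\end{equation}
The choice $\lambda=\delta$ gives $\delta\log(1+\delta)\le D$.

We claim that $\delta^2\le eD/2$. If $\delta\le0.775$, this follows
from $\log(1+\delta)/\delta>0.74>2/e$. If $0.775<\delta<1$, write
$\delta=ue^{1-u}$ with $0.44<u<1$, and take $\lambda=u/(1-u)$. Then
$\lambda\ge\delta$, because $(1-u)e^{1-u}\le0.56\,e^{0.56}<1$. Now
\eqref{eq:profile} reads $u\le D$, while
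$\delta^2/u=ue^{2-2u}\le e/2$. If $\delta=1$, letting
$\lambda\to\infty$ gives $D\ge1$. This proves the claim and
\eqref{eq:sharp}. Since $D_5\le1.63\,S^2$ and $1.63\,e/2<9/4$, it also
proves $\delta\le\frac32S$.

For the Hellinger distance put $g=\frac13\,d(\mu-\nu)/d(\mu+\nu)$, with
$|g|\le1/3$ everywhere, and
$\Delta=9\int g^2d(\mu+\nu)\ge\Hel(\mu,\nu)^2$. Apply
\eqref{eq:master} to $\mu_n$ with $K=6$, $\lambda=1$ and
$w=\frac34(1+g)\in[\frac12,1]$. Let $A$ increase to $\R^d$, so that
$\beta\to0$, and then let $n\to\infty$. Using
$\log(1+g)\ge g-\frac34g^2$, we get
\begin{align*}
 D_6&\ge\int\log(1+g)\,d\mu-\log\int(1+g)\,d\frac{\mu+\nu}2\\
 &\ge\frac12\int g\,d(\mu-\nu)-\frac34\int g^2d\mu
 \ \ge\ \frac\Delta6-\frac\Delta{12}.
\end{align*}
Hence $\Delta\le24S^2$.
\end{proof}

\subsection{Optimality}

\begin{proposition}\label{prop:sharp}
Consider positive semidefinite kernels, in any fixed dimension. For every
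$\lambda>0$ and $q\in(0,1)$, equality in \eqref{eq:intro2} is
approached by examples in which $\nu(A)\to q$ and $B$ has a positive
limit. The constant $\sqrt{e/2}$ in \eqref{eq:sharp} is optimal. The
first inequality in \eqref{eq:sharp} is optimal at every $\delta$ with
$(1+\delta)\log(1+\delta)<1$, in particular for $0<\delta\le0.76$.
\end{proposition}

\begin{proof}
It suffices to treat $d=1$, since independent Gaussian coordinates can
be appended to both laws. Let $s(u)=1$ on $(0,q]$ and
$s(u)=u^2/(u+\lambda)^2$ on $(q,1]$. Put $x(u)=-\int_u^1s(v)\,dv/v$.
Its inverse $G$ is a distribution function on $(-\infty,0]$ with
$s(G)G'=G$.

Let $a=N/(N+1)$. On $(-\infty,0)$ give $\mu$ the density $ae^x$ and
$\nu$ the density $aG'$. On $(0,\infty)$ give both the density
$ae^{-Nx}$. Put $\tau=s(G)$ on the negative half-line and $\tau=1$ on
the positive one. The density $p$ of $\nu$ satisfies
$(\tau p)'=-V'p$, with $\tau p$ continuous at $0$. So $\tau(X)$ is a
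Stein kernel relative to $\mu$. For $A=(-\infty,x(q)]$, in the limit
$N\to\infty$ we have $\nu(A)=q$ and
\[
 B^2=\int_q^1\frac{\lambda^2\,du}{(u+\lambda)^2},\qquad
 \log\mu(A)=-\int_q^1\frac{u\,du}{(u+\lambda)^2}
 =\log\frac{q+\lambda}{1+\lambda}+\frac{B^2}\lambda .
\]
This is equality in \eqref{eq:intro2}.

For $\lambda=1$ and $q\to0$ we get $B^2\to1/2$ and
$\mu(A)-\nu(A)\to\sqrt e/2$, which gives the constant $\sqrt{e/2}$.
Next take $\lambda=\delta$. As $q$ varies, $B^2$ takes every value in
$(0,\delta/(1+\delta))$. If $(1+\delta)\log(1+\delta)<1$, we can
therefore arrange $B^2=\delta\log(1+\delta)$, and then
$\mu(A)=q+\delta$.
\end{proof}

\begin{remark}
Let $\mu$ be standard Gaussian on $\R$. Take $X=0$ and $\tau=0$ with
probability $\eta$, and otherwise $X\sim\mu$ and $\tau=1$. Then
$S^2=\eta=\TV(\mu,\nu)$ and $\Hel(\mu,\nu)\ge S$, while the relative
entropy of $\nu$ with respect to $\mu$ is infinite. So the Hellinger
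bound has the right order and has no entropic analogue. The case
$\eta=1$ shows that the best constant in \eqref{eq:intro1} lies in
$[1,3/2]$. We have not determined it.
\end{remark}

For the Gaussian target we can identify the best constant in the limit
of small discrepancy.

\begin{theorem}\label{th:gauss}
There is an absolute constant $c$ such that, if $\mu$ is the standard
Gaussian law on $\R^d$ and $\tau$ is any Stein kernel of $X\sim\nu$
relative to $\mu$,
\[
 \TV(\mu,\nu)\le\tfrac12S+c\,S^{4/3}.
\]
The factor $1/2$ cannot be lowered in any dimension.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:tv} we may assume $\frac32S<1/27$. Let $A$ be
compact with $\delta:=\mu(A)-\nu(A)>0$, so that $\delta\le\frac32S$.
Write $p=\mu(A)$, and choose $\lambda=2p\delta$ and
$K=1+2\delta^{1/3}$. Inequality \eqref{eq:approx} holds for $U=V$ with
no error. Moreover $e^{H_\eps^0-U}\le J_\eps$, and $m=1$ in
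Lemma~\ref{lem:jac}. The argument leading to \eqref{eq:lower}, with
the second part of Lemma~\ref{lem:mean}, gives
\begin{align*}
 \liminf\int H^0_\eps\,d\nu
 &\ge\lambda\log\frac{(1+\lambda)p}{p-\delta+\lambda+\beta}
 \ge\frac{2\delta\,(\delta-2p(1-p)\delta-\beta)}{1+\lambda}
 \ge\frac{\delta^2}{1+2\delta}-2\delta\beta ,
\end{align*}
where we used $\log x\ge1-1/x$. As in \eqref{eq:upper},
\[
 \int(H^0_\eps+2\delta k_\eps)\,d\nu\le\E\sum_i\Big[(1-s_i)(t_i-1)
 -\frac{(t_i-1)^2}{t_i}+2\delta\,\II(t_i>K_\eps)\Big].
\]
Here $1/t_i\ge1-2\delta^{1/3}$. For small $\eps$, a saturated
eigenvalue satisfies $2\delta\le\delta^{1/3}(t_i-1)^2$. So each term
is at most
\[
 (1-s_i)(t_i-1)-(1-3\delta^{1/3})(t_i-1)^2
 \le\frac{(1-s_i)^2}{4(1-3\delta^{1/3})}.
\]
It follows that $4\delta^2\le S^2(1+2\delta)/(1-3\delta^{1/3})$.
Together with $\delta\le\frac32S$ and inner regularity, this proves
the bound.

For optimality take $d=1$, and let $\varphi$ be the Gaussian density.
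Let $\nu$ have density $f_N\varphi$, with $f_N$ proportional to
$1+\eta\operatorname{sign}(\cos Nx)$ and $0<\eta<1$. Its kernel
satisfies
\[
 \tau(x)f_N(x)=\frac1{\varphi(x)}\int_{|x|}^\infty yf_N(y)\varphi(y)\,dy,
\]
which tends boundedly to $1$ as $N\to\infty$. Hence
$S^2\to\eta^2/(1-\eta^2)$ and $\TV(\mu,\nu)\to\eta/2$. Let $\eta\to0$.
\end{proof}

\subsection{Comparing the Stein kernels of two distributions}

We now drop log-concavity. We begin in the univariate setting of
\eqref{eq:LRS}.

\begin{corollary}\label{cor:1d}
Let $p_1$ be a continuous positive density on an open interval $\cI$,
and let $p_2$ be a density which is positive exactly on a subinterval
of $\cI$. Let $\omega$ be nonincreasing and nonconstant on $\cI$, with
$\E\omega(X_1)=\E\omega(X_2)=0$, and put
$r=\cT_2^{-1}\omega/\cT_1^{-1}\omega$. If $\omega(X_2)$ and $r(X_2)$
are square integrable, then \eqref{eq:intro2} and \eqref{eq:sharp}
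hold for the laws $\mu$ of $X_1$ and $\nu$ of $X_2$, with
\[
 B^2=\E\big(1-\sqrt{r(X_2)}\big)^2 .
\]
\end{corollary}

\begin{proof}
The functions $P_i(x)=\int_{-\infty}^x\omega p_i$ are nonnegative and
tend to zero at the ends of $\cI$, and $P_1>0$ on $\cI$. Let $y(x)$ be
a primitive of $p_1/P_1$. Define $V(y(x))=-\log P_1(x)$, and
$V=\infty$ outside $y(\cI)$. Then $V'(y(x))=-\omega(x)$ almost
everywhere, so $V$ is convex, and it is lower semicontinuous. The
variable $y(X_1)$ has density $e^{-V}$. For $\phi\in C_c^\infty(\R)$,
integrating $(P_2\cdot\phi'\circ y)'$ over $\cI$ gives
\[
 \E[-\omega(X_2)\,\phi'(y(X_2))]=\E[r(X_2)\,\phi''(y(X_2))].
\]
By Lemma~\ref{lem:moment}, $r(X_2)\ge0$ is a Stein kernel of $y(X_2)$
relative to $e^{-V}$. Since $y$ is injective, the claim follows from
Theorem~\ref{th:main} and Corollary~\ref{cor:tv}.
\end{proof}

\begin{remark}
The univariate bounds of \cite{CPU,PP,LRS,ES} use $L^1$ norms of the
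difference of the kernels. Corollary~\ref{cor:1d} is a sharp
inequality for a different discrepancy, and we do not claim that it
implies them.
\end{remark}

In higher dimension the change of variables is given by a moment map.
Cordero-Erausquin and Klartag \cite{CK} proved that every centered
integrable $X_1$ not supported on a hyperplane has the law of
$\nabla V(Y_1)$, where $Y_1$ has density $e^{-V}$ for some lower
semicontinuous convex $V$. Let $V^*$ be the Legendre transform of $V$.

\begin{definition}
The vector $X_1$ is \emph{regular} if $V$ can be chosen so that $V^*$ is
$C^2$ with positive definite Hessian on an open convex set $\cI$, and
has no subgradient outside $\cI$. We then put
$\tau_1=(\nabla^2V^*)^{-1}$.
\end{definition}

The matrix $\tau_1$ is the Stein kernel constructed by Fathi \cite{F}.

\begin{example}
The following centered laws are regular, and so are their products.
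\begin{enumerate}[(a)]
\item A law with a continuous positive density on an open interval.
 Take $\omega(x)=-x$ in the last proof. Then $(V^*)'=y$ and $\tau_1$
 is the usual kernel. At a finite endpoint $y$ diverges, because
 $y'=-P_1'/(xP_1)$.
\item A law whose density is smooth and positive on a convex body, up
 to the boundary. In this case $\nabla V$ is a diffeomorphism from
 $\R^d$ onto the interior of the body \cite[Theorem 1.1]{BB}.
\item A law with a positive, locally H\"older density $p_1$ on $\R^d$.
 Here $V^*$ is finite everywhere, and
 $\int_{\partial V^*(F)}e^{-V}=\int_Fp_1$ for Borel $F$. So $V^*$ is
 an Alexandrov solution of
 $\det\nabla^2V^*=p_1\exp(x\cdot\nabla V^*-V^*)$, whose right side is
 locally bounded away from $0$ and $\infty$. We apply Caffarelli's
 interior theory \cite[Chapter 4]{Fi}. The contact set of $V^*$ with a
 supporting plane is a point or has no extreme point. In the second
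 case it contains a line, and the Monge--Amp\`ere measure would
 vanish. Thus $V^*$ is strictly convex and has a locally H\"older
 gradient. The right side is then locally H\"older, and so $V^*$ is
 $C^2$ with positive definite Hessian.
\end{enumerate}
\end{example}

\begin{theorem}\label{th:two}
Let $X_1$ be regular. Let $X_2$ be square integrable with values in
$\cI$, and let $\tau_2(X_2)$ be an integrable matrix such that
\[
 \E[X_2\,g(X_2)]=\E[\tau_2(X_2)\nabla g(X_2)]
 \qquad\text{for all }g\in C^1_c(\cI).
\]
Put $S_{12}^2=\E\|\tau_2(X_2)\tau_1(X_2)^{-1}-I\|^2$. Then
\[
 \TV(X_1,X_2)\le\tfrac32\,S_{12}\qquad\text{and}\qquad
 \Hel(X_1,X_2)\le5S_{12}.
\]
\end{theorem}

\begin{proof}
Assume $S_{12}<\infty$. Put $X=\nabla V^*(X_2)$ and $\xi=X_2$, so that
$\xi\in\partial V(X)$. Let $\phi,\chi\in C_c^\infty(\R^d)$ with
$\chi(0)=1$, and set
\[
 g_i(x)=\chi(x/n)\,(\partial_i\phi)(\nabla V^*(x)).
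\]
This function has compact support in $\cI$. Indeed, if $x_j\to x$ and
$\nabla V^*(x_j)$ stays bounded, then $V^*$ has a subgradient at $x$,
so $x\in\cI$. Apply the $i$th component of the hypothesis to $g_i$,
sum over $i$ and let $n\to\infty$. We obtain
\[
 \E[\xi\cdot\nabla\phi(X)]
 =\E\langle\tau_2(X_2)\tau_1(X_2)^{-1},\nabla^2\phi(X)\rangle .
\]
By Lemma~\ref{lem:moment}, the symmetric part of
$\tau_2(X_2)\tau_1(X_2)^{-1}$ is a Stein kernel of $X$ relative to
$e^{-V}$. Its discrepancy is at most $S_{12}$. The map $\nabla V^*$ is
injective on $\cI$ and sends $\nabla V(Y_1)$ to $Y_1$. So the distances
between $X_1$ and $X_2$ equal those between $Y_1$ and $X$, and
Corollary~\ref{cor:tv} applies.
\end{proof}

\section{Stein bounds}\label{sec:bounds}

By Corollary~\ref{cor:tv}, every bound on a Gaussian Stein discrepancy
is also a bound in total variation and in Hellinger distance. We give
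two examples, with $Z$ standard Gaussian in $\R^d$.

\subsection{Sums of independent vectors}

\begin{corollary}
Let $\zeta_1,\dots,\zeta_n$ be independent copies of a centered vector
$\zeta$ with identity covariance. Suppose that
$\operatorname{Var}g(\zeta)\le C_P\,\E|\nabla g(\zeta)|^2$ for all
smooth Lipschitz $g$. Then $W_n=n^{-1/2}\sum_i\zeta_i$ satisfies
\[
 \TV(W_n,Z)\le\frac32\sqrt{\frac{(C_P-1)d}n},\qquad
 \Hel(W_n,Z)\le5\sqrt{\frac{(C_P-1)d}n}.
\]
\end{corollary}

\begin{proof}
We recall the kernel bound of Courtade, Fathi and Pananjady
\cite{CFP}. For smooth $\phi$ with bounded Hessian,
$|\E[\zeta\cdot\nabla\phi(\zeta)]|^2\le
C_Pd\,\E\|\nabla^2\phi(\zeta)\|^2$. The Riesz representation theorem
gives a Stein kernel $\tau(\zeta)$ with $\E\|\tau(\zeta)\|^2\le C_Pd$,
and quadratic $\phi$ show that $\E\tau(\zeta)=I$. By independence,
$n^{-1}\sum_i\tau(\zeta_i)$ is a Stein kernel of $W_n$ with
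$S^2\le(C_P-1)d/n$.
\end{proof}

The entropic bounds under a Poincar\'e inequality in \cite{CFP,DWX}
pass through the Fisher information. Here $\zeta$ need not have a
density; it may be uniform on a sphere, for instance.

\subsection{Vectors on Wiener space}

In this subsection $D$ and $L$ are the Malliavin derivative and the
Ornstein--Uhlenbeck generator, as in \cite{NP}.

\begin{corollary}
Let $F=(F_1,\dots,F_d)$ have centered components in
$\mathbb D^{1,2}$. Then
\[
 \TV(F,Z)\le\frac32\Big(\sum_{i,j}
 \E\big(\delta_{ij}-\langle DF_j,-DL^{-1}F_i\rangle\big)^2\Big)^{1/2}.
\]
If each $F_i$ lies in a Wiener chaos, of any order, and $F$ has
identity covariance, then
\begin{equation}\label{eq:fourth}
 \TV(F,Z)\le\tfrac32\sqrt{\E|F|^4-\E|Z|^4}.
\end{equation}
\end{corollary}

\begin{proof}
By Malliavin integration by parts, the symmetric part of the matrix
$(\langle DF_j,-DL^{-1}F_i\rangle)_{i,j}$ is a Stein kernel of $F$
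\cite[Chapter 6]{NP}. For chaotic vectors with identity covariance,
Nourdin and Rosi\'nski \cite[proof of Theorem 4.3]{NR} bound the double
sum by $\E|F|^4-\E|Z|^4$.
\end{proof}

A bound of the form \eqref{eq:fourth} with an extra logarithmic factor
was proved in \cite{NPS}. The regularity results of \cite{HMP} remove
the logarithm asymptotically, for fixed dimension and fixed orders.
Inequality \eqref{eq:fourth} is non-asymptotic, and its constant
depends neither on the dimension nor on the orders.

\end{document}
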